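\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{q}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\renewcommand{\Pr}{\operatorname{\bf Pr}}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Anisotropic diffusion limited aggregation]{Diffusion limited aggregation with strongly anisotropic walks attains Kesten's exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kesten, a planar Diffusion Limited Aggregation (DLA) cluster of $n$ particles has radius $O(n^{2/3})$. It was predicted in 1985 that the exponent $2/3$ is attained when growth has a preferred axis. However, no lower bound of larger order than $\sqrt n$ has been proved for a nearest-neighbor walk on $\Z^2$.

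We prove the predicted law for strongly anisotropic diffusion. Let vertical steps be $\e^2$ times as likely as horizontal ones, where $1/n\le\e\le(\log n)^{-400}$. Then the cluster reaches height $(1+o(1))(9\e n^2/8\pi^2)^{1/3}$ on each side of the seed, each end is a single arm, and the mass has an explicit limiting profile. The limit $n\to\infty$ with $\e$ fixed remains open.
\end{abstract}
\maketitle

\section{Introduction}
In Diffusion Limited Aggregation (DLA), due to Witten and Sander \cite{WS}, a cluster grows from a seed by capturing random walkers that are released one after another from infinity. Simulations in the plane produce a branched set whose radius is a power of the number $n$ of particles, with exponent well above $1/2$.

The rigorous theory is one-sided. Kesten \cite{Kesten} proved that the radius on $\Z^2$ is $O(n^{2/3})$; see \cite{BY17,LS} for extensions. From below, only the order $\sqrt n$ forced by volume is known. Dembo and Junge \cite{DJ} recently showed that a positive fraction of the cluster lies outside any compact shape scaled to area $n$, and they list as open the statement that the radius divided by $\sqrt n$ tends to infinity. Long arms have been established in other settings: on weighted trees \cite{BPP}, on cylinders with a rapidly mixing base \cite{BY08}, on the Boolean lattice \cite{FP}, for walks with long jumps on $\Z$ \cite{AABK}, and in a conformal model whose growth rule concentrates at the tips \cite{STV}.

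There is one planar situation in which physicists expect an exact answer. Ball, Brady, Rossi and Thompson \cite{BRRT} argued that a preferred axis turns the cluster into a needle of length $n^{2/3}$ and width $n^{1/3}$, so that Kesten's exponent is attained. They introduced the anisotropy through the sticking probability. Anisotropy in the diffusion itself was simulated in \cite{JKB,Meakin}, and further numerical work on the exponent $2/3$ appears in \cite{MCE,PHF}. We know of no proof for either form of anisotropy.

Here we treat anisotropic diffusion. For $0<\e\le\frac12$, consider the walk on $\Z^2$ that takes each horizontal step with probability $\frac{1}{2(1+\e^2)}$ and each vertical step with probability $\frac{\e^2}{2(1+\e^2)}$. Let $A_0=\{(0,0)\}$. To form $A_{k+1}$, run the walk from infinity until it hits $A_k$, and add the last site it visited before doing so. The site it hit is the \emph{parent} of the new site. This is the sticking rule of \cite{AABK,FP}, and every walker sticks. \emph{Row} $y$ is the set $\Z\times\{y\}$. We write $Y_k^+$ and $-Y_k^-$ for the top and bottom rows of $A_k$.

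Throughout, $\e=\e(n)$ satisfies
\begin{equation}\label{range}
\frac1n\le\e\le\frac1{(\log n)^{400}},
\end{equation}
and we put
\[
h_n=\left(\frac{9\e n^2}{8\pi^2}\right)^{1/3}.
\]

\begin{theorem}\label{t.height}
W.h.p.,\footnote{That is, with probability tending to $1$ as $n\to\infty$.} uniformly for $k\le n$,
\[
Y_k^\pm=(k/n)^{2/3}h_n+o(h_n).
\]
In particular $Y_n^+\approx Y_n^-\approx h_n$.
\end{theorem}

\begin{theorem}\label{t.mass}
Let $\xi,\zeta$ be independent and uniform on $[0,1]$. For every interval $J\subset\R$, w.h.p.
\[
\frac1n\,\bigl|\{(x,y)\in A_n: y/h_n\in J\}\bigr|=\Pr\bigl(\xi^{2/3}\cos\pi\zeta\in J\bigr)+o(1).
\]
\end{theorem}

So the $n$ particles are spread over order $\e^{1/3}n^{2/3}$ rows, with order $(n/\e)^{1/3}$ particles per row on average in every macroscopic stretch of the needle. The needle points in the direction in which the walk is slow. Our last theorem says that each end of it is a single arm.

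\begin{theorem}\label{t.arm}
W.h.p.\ the following hold for all $k\le n$ and $j\ge0$, together with their analogues for the bottom of the cluster.
\begin{enumerate}[(a)]
\item Every site in the top $j+1$ rows of $A_k$ is within $(j+1)\e^{-1/2}\log^8n$ columns of every site in its top row.
\item If $N=2j+\lceil\log n\rceil\le Y_k^+$, then all sites in the top $j+1$ rows of $A_k$ descend from one site in row $Y_k^+-N$.
\end{enumerate}
\end{theorem}

Taking $\e=(\log n)^{-400}$, Theorems \ref{t.height} and \ref{t.arm} show that the radius of $A_n$ is $n^{2/3+o(1)}$. Equivalently, for a given small $\e$ the predicted law holds throughout the range $1/\e\le n\le\exp(\e^{-1/400})$, with errors that vanish as $\e\to0$. We have not optimized the number $400$. The theorems do not cover fixed $\e$ with $n\to\infty$, and in particular they say nothing about simple random walk.

The proof is modeled on the way Frieze and Pegden \cite{FP} found an isolated path at the top of the Boolean lattice. DLA is not monotone, so one cannot replace the bulk of the cluster by a worst case. They instead stop the process when the level sizes first cross a prescribed curve, which gives bounds on all the relevant levels with no understanding of the bulk. Like Kesten, they also limit the climb of the cluster by counting time-ordered chains of particles.

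For us the levels are rows, and the curve is a narrow wedge behind each tip. While the cluster stays in these wedges we can compute the growth rates at the tips, and we can show that all other vertical steps are much slower. The new observation is that only one particle can be the first in its row. If two rival branches both keep up with the top, then one of them has made slow steps in half of the rows, and a chain count rules this out. It follows that the cluster never leaves the wedges.

\subsection*{Notation}
We write $\La=\log n$, and $a_n\approx b_n$ for $a_n=(1+o(1))b_n$. Constants $c,C$, and those in $O(\cdot)$, are absolute unless stated otherwise, and $n$ is large. We set
\begin{equation}\label{params}
\theta=\e^{1/2}\La^8\le\La^{-192},\qquad \delta=\La^{10}\theta^{1/3}\le\La^{-54}.
\end{equation}
From now on we identify $(x,y)\in\Z^2$ with the point $z=(z_1,z_2)=(\e x,y)$ of $\e\Z\times\Z$. Distances, diameters and the closed balls $B(z,r)$ refer to this embedding, in which the walk is isotropic at large scales.

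\section{Sticking rates}\label{s.rates}
This section concerns a fixed cluster. Its goal is Lemma \ref{l.rates}, which estimates where the next particle sticks.

Let $c(z,w)=1$ for horizontal neighbors and $c(z,w)=\e^2$ for vertical neighbors, and let $\Delta f(z)=\sum_wc(z,w)(f(w)-f(z))$. The words harmonic and subharmonic refer to $\Delta$. We run the walk in continuous time with generator $\Delta/(2\e^2)$. Its coordinates are then independent, each has variance $t$ at time $t$, and vertical steps occur at rate $1$.

We use the following standard facts; see \cite[Chapter III]{Spitzer} and \cite[Chapters 4 and 6]{LL}. The potential kernel
\begin{equation}\label{kernel}
a(\e x,y)=\frac{\e}{2\pi}\iint_{[-\pi,\pi]^2}\frac{1-\cos(x\psi+y\phi)}{2-2\cos\psi+\e^2(2-2\cos\phi)}\,d\psi\,d\phi
\end{equation}
satisfies $\Delta a=2\pi\e\mathbf 1_{\{0\}}$ and $a(z)=\log|z|+O_\e(1)$ as $z\to\infty$. For finite nonempty $A$ there is a unique function $U_A$ that vanishes on $A$, is harmonic off $A$, and differs from $a$ by a bounded function. It is nonnegative, and hence subharmonic everywhere. The walk from infinity enters $A$ by the step from $z$ to $w$ with probability
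\begin{equation}\label{glue}
\frac{c(z,w)U_A(z)}{2\pi\e}.
\end{equation}

We need two hitting estimates that are uniform in $\e$. They are proved in Appendix \ref{s.app}.

\begin{lemma}\label{l.hit}
Let $A$ be a finite connected set.
\begin{enumerate}[(a)]
\item For each $\kappa\ge1$ there is $c(\kappa)>0$ with the following property. If $1\le r\le\kappa(1+\diam A)$ and $\dist(z,A)\le r$, then the walk from $z$ hits $A$ before leaving $B(z,3r)$ with probability at least $c(\kappa)$.
\item If $1\le R\le\min(n,\diam A)$, then the walk from $z$ leaves $B(z,R)$ before hitting $A$ with probability at most
\[
\La^3\sqrt{(1+\dist(z,A))/R}.
\]
\end{enumerate}
\end{lemma}

The anisotropy enters through the next lemma, which says that one occupied site blocks its row.

\begin{lemma}\label{l.row}
Let $z,w$ lie in the same row, at distance $d\le1$. Suppose that $f\ge0$, that $f(w)=0$, and that $f$ is subharmonic at all sites of this row on the same side of $w$ as $z$. Then $f(z)\le3d\max_{B(w,2)}f$.
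\end{lemma}
\begin{proof}
Stop the walk from $z$ when it hits $w$, makes a vertical step, or reaches distance at least $1$ from $w$. It stops in $B(w,2)$. By gambler's ruin, the horizontal coordinate reaches distance $1$ before $w_1$ with probability at most $d$, and it does one or the other in expected time at most $(1+\e)d$. So the walk stops away from $w$ with probability at most $3d$. Now apply optional stopping.
\end{proof}

Call a connected set $A$ \emph{thin} if it meets at most $n+1$ rows and
\begin{equation}\label{thin}
|z_1-w_1|\le\theta\,(|z_2-w_2|+1)
\end{equation}
for every $z\in A$ and every $w$ in the top or bottom row of $A$. We denote the number of rows that $A$ meets by $H$.

\begin{lemma}\label{l.upper}
If $A$ is thin, then for all $z$,
\begin{equation}\label{U1}
U_A(z)\le\La^4\sqrt{(1+\dist(z,A))/H}.
\end{equation}
If $z$ is at distance $d$ from a site of $A$ in its own row, then
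\begin{equation}\label{U2}
U_A(z)\le\La^5\min(d,\sqrt d)\,H^{-1/2}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $w$ in the top row, and write $r=|z-w|$. By Taylor's formula,
\[
\e^{-2}\Delta(\log r-1/r)=-r^{-3}+O(r^{-4}),
\]
which is negative when $r$ exceeds an absolute constant $r_0$. Put $R=2H+r_0$, so that $A\subset B(w,R)$, and let $M=\max_{B(w,R)}U_A$. Outside this ball $U_A-(\log r-1/r)$ is bounded and subharmonic. Since the walk is recurrent,
\[
U_A(z)\le M+\log(r/R)+2\qquad(r>R).
\]
By Lemma \ref{l.hit}(a), a walk started in $B(w,R)$ hits $A$ before leaving $B(w,4R)$ with probability at least $c$. Hence $M\le(1-c)(M+\log5+2)$, and so $M=O(1)$.

This proves \eqref{U1} when $H=1$ or $\dist(z,A)\ge H$. Otherwise, stop the walk from $z$ when it hits $A$ or leaves $B(z,H-1)$. At that point $U_A=O(1)$, and Lemma \ref{l.hit}(b) gives \eqref{U1}. For $d\ge1$, \eqref{U2} follows from \eqref{U1}. For $d\le1$ it follows from \eqref{U1} and Lemma \ref{l.row}.
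\end{proof}

Next we solve the problem for a vertical segment. Let $u_j=4^{-j}\binom{2j}j$, and let $\mu_j=u_ju_{H-1-j}$, $0\le j<H$, be the discrete arcsine distribution. Note that $\max_j\mu_j=O(H^{-1/2})$. Define
\[
\alpha_H=\frac{\sqrt{\pi H}\,\Gamma(H)}{\Gamma(H+\frac12)},\qquad\beta_H=\pi\sqrt H\,u_{H-1}.
\]
Taking ratios of consecutive terms and using Stirling's formula shows that both sequences decrease to $\sqrt\pi$. They start at $\alpha_1=2$ and $\beta_1=\pi$.

\begin{lemma}\label{l.slit}
Let $I=\{0\}\times\{0,\dots,H-1\}$ and $V(z)=\sum_j\mu_j\,a(z-(0,j))$. There is a number $v$ such that $U_I=V-v+O(\e^2H^{-1/2})$ everywhere. Moreover,
\[
\sqrt H\,U_I(0,H)=\alpha_H+O(\e^2),\qquad \sqrt H\,U_I(\pm\e,H-1)=\e\beta_H+O(\e^2).
\]
\end{lemma}
\begin{proof}
Write $\omega=2\sin(\phi/2)$. Integrating over $\psi$ in \eqref{kernel} gives
\[
a(0,y)=\int_0^\pi\frac{1-\cos y\phi}{\omega\sqrt{1+\e^2\omega^2/4}}\,d\phi .
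\]
Let $a_0(y)$ be this integral with $\e=0$. Then
\[
a_0(y+1)-a_0(y)=\int_0^\pi\sin\bigl((y+\tfrac12)\phi\bigr)\,d\phi=\frac1{y+\frac12}.
\]
The function $\omega^{-1}\bigl((1+\e^2\omega^2/4)^{-1/2}-1\bigr)$ and its first two derivatives are $O(\e^2)$ on $[0,\pi]$. Integrating by parts twice, we find that $a(0,y)-a_0(y)$ is a constant plus $O(\e^2/(1+y^2))$. So $V(0,y)$ differs from $V_0(y)=\sum_j\mu_ja_0(y-j)$ by a constant plus $O(\e^2H^{-1/2})$.

Comparing residues shows that
\[
V_0(y+1)-V_0(y)=\sum_{j=0}^{H-1}\frac{\mu_j}{y-j+\frac12}=\frac{\prod_{i=0}^{H-2}(y-i)}{\prod_{j=0}^{H-1}(y-j+\frac12)}.
\]
This vanishes for $0\le y\le H-2$, and equals $\alpha_HH^{-1/2}$ at $y=H-1$. Thus $V=v+O(\e^2H^{-1/2})$ on $I$ for some $v$. As $U_I-V$ is bounded and harmonic off $I$, the first claim follows, and with it the formula for $U_I(0,H)$.

Finally, $\Delta V(0,H-1)=2\pi\e u_{H-1}$. The two vertical edges contribute $O(\e^2H^{-1/2})$ to the left side, and the two horizontal edges contribute equally. This gives the last formula.
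\end{proof}

\begin{lemma}\label{l.compare}
Let $A$ be thin, let $w$ be in its top row, and let $I$ be the vertical segment through $w$ that meets the same rows as $A$. Then $D=|U_A-U_I|$ is at most $\La^5\theta^{1/2}$ everywhere, and at most $\delta H^{-1/2}$ on $B(w,2)$.
\end{lemma}
\begin{proof}
A site of $A\cup I$ that is $j$ rows below $w$ is within distance $\theta(j+1)$ of sites of both $A$ and $I$ in its own row. Both sets are thin, so by \eqref{U2} we have $D\le\La^5\sqrt{\theta(j+1)/H}$ at such a site. Since $U_A-U_I$ is bounded and harmonic off $A\cup I$, the value $D(z)$ is at most the expected value of $D$ where the walk from $z$ first hits $A\cup I$. This gives the first bound.

Now let $z\in B(w,2)$ and $8\le j<H$. If the walk first hits $A\cup I$ at least $j$ rows below $w$, then it leaves $B(z,j/2)$ before hitting $I$. By Lemma \ref{l.hit}(b) this has probability $O(\La^3j^{-1/2})$. Summing over $O(\La)$ dyadic ranges of $j$ gives $D(z)=O(\La^9\theta^{1/2}H^{-1/2})$, which suffices.
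\end{proof}

For neighbors $w\in A$ and $z\notin A$, define the \emph{rate} of the step from $w$ to $z$ to be
\begin{equation}\label{rate}
\e^{-1}\sqrt H\,c(z,w)\,U_A(z).
\end{equation}
By \eqref{glue}, the rates are proportional to the sticking probabilities, and they sum to $2\pi\sqrt H$. We call a horizontal step \emph{lateral}. A vertical step is \emph{leading} if the row of $z$ does not meet $A$, and \emph{trailing} otherwise.

\begin{lemma}\label{l.rates}
If $A$ is thin, then the following hold, and likewise with the top row replaced by the bottom row.
\begin{enumerate}[(a)]
\item Every lateral step has rate at most $\La^5$. The two lateral steps outward from the extreme sites of the top row each have rate $\beta_H+O(\delta)$.
\item Every leading step has rate $\e(\alpha_H+O(\delta))$.
\item Every trailing step has rate at most $\e\delta$.
\item The trailing steps into the top row have total rate at most $\e\La^{22}$.
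\end{enumerate}
\end{lemma}
\begin{proof}
The first part of (a) is \eqref{U2} with $d=\e$. For the second, let $w$ be the rightmost site of the top row. The function $D$ of Lemma \ref{l.compare} vanishes at $w$ and is subharmonic to the right of $w$ in its row. By Lemma \ref{l.row} it is at most $3\e\delta H^{-1/2}$ at the right neighbor of $w$, and Lemma \ref{l.slit} gives the rate. The left end is the same. Part (b) follows directly from Lemmas \ref{l.slit} and \ref{l.compare}.

For (d), each target site is within $2\theta$ of a fixed site of $A$ in the top row. There are at most $5\theta/\e$ targets, and by \eqref{U2} each has rate at most $2\e\theta\La^5$. The total is at most $10\theta^2\La^5\le\e\La^{22}$.

For (c), let $z$ be the target of a trailing step. We must show that $U_A(z)\le\delta H^{-1/2}$. Let $w\in A$ lie in the extreme row nearer to $z$, and put $j=|z_2-w_2|$. By \eqref{thin}, $z$ is within $3\theta(j+1)$ of a site of $A$ in its own row. If $j+1\le\theta^{-2/3}$, then \eqref{U2} suffices.

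Suppose that $j+1>\theta^{-2/3}$. Put $s=1+2\theta j$, so that $s/j\le4\theta^{2/3}$. The strip $\Sigma=\{x:|x_1-w_1|\le s\}$ contains $z$. It also contains a site of $A$ in every row within distance $j$ of $z$. We claim that
\begin{equation}\label{side}
\Pr_z\bigl(\text{leave }B(z,j/2)\text{ before hitting }A\bigr)=O\bigl(\La^3s^{-1/2}\cdot\La^2s/j\bigr).
\end{equation}
The walk must first leave $B(z,s)$, and Lemma \ref{l.hit}(b) gives the factor $\La^3s^{-1/2}$. Cut the rest of the walk alternately into \emph{waits}, which last until it is in $\Sigma$, and \emph{trials}, which last until it has moved more than $6s$. By Lemma \ref{l.hit}(a), a trial that starts in $B(z,j/2)$ hits $A$ with probability at least $c$. Choose $M=O(\La)$ with $(1-c)^M\le n^{-10}$, and put $\rho=j/(8M)$, which is much larger than $s$.

Each wait starts within $7s$ of $\Sigma$, so it covers distance $\rho$ with probability $O(s/\rho)$. To see this, let $x$ be the distance from the nearest column of $\Sigma$, let $y$ be the vertical displacement, and apply optional stopping to the harmonic function $y^2+x(2\rho-x)$, stopping when $x=0$ or $\max(x,|y|)\ge\rho/2$. If none of the first $M$ waits covers distance $\rho$, then the first $M$ trials all take place in $B(z,j/2)$. So the conditional probability of leaving this ball before hitting $A$ is $O(Ms/\rho)+n^{-10}=O(\La^2s/j)$. This proves \eqref{side}.

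Where the walk leaves $B(z,j/2)$, we have $U_A\le\La^4\sqrt{j/H}$ by \eqref{U1}. Therefore
\[
U_A(z)=O\bigl(\La^9\sqrt{s/j}\,H^{-1/2}\bigr)=O\bigl(\La^9\theta^{1/3}H^{-1/2}\bigr),
\]
which is at most $\delta H^{-1/2}$.
\end{proof}

\section{Long arms}
We now turn to the growing cluster, and prove Theorems \ref{t.arm}, \ref{t.height} and \ref{t.mass} in that order.

\subsection{Setup}
Grow the cluster in continuous time, performing each step at its rate \eqref{rate}. The successive states are distributed as $A_0,A_1,\dots$. Let $\sigma$ be the first time at which the cluster is not thin or $n$ particles have been added. Lemma \ref{l.rates} applies to every step made up to and including time $\sigma$. Put
\[
\lambda=\sqrt\e/\La .
\]

\begin{lemma}\label{l.wait}
W.h.p., up to time $\sigma$ no row stays the top row, or the bottom row, for longer than $1/\lambda$.
\end{lemma}
\begin{proof}
By Lemma \ref{l.rates}(a), the top row gains sites at rate at least $2$. So after time $1/(2\lambda)$ it has at least $1/(2\lambda)$ sites, except with probability $e^{-c/\lambda}$. From then on, by Lemma \ref{l.rates}(b), it is superseded at rate at least $\e/(2\lambda)$. It survives a further time $1/(2\lambda)$ with probability at most $e^{-\La^2/4}$. A union bound over the $O(n)$ rows finishes the proof.
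\end{proof}

\subsection{Counting lineages}
A \emph{lineage} is a sequence of sites of the cluster, each the parent of the next. Its \emph{duration} is the time between the arrivals of its first and last sites. Each of its steps is lateral, leading or trailing, according to the state of the cluster when that step was made.

\begin{lemma}\label{l.chain}
W.h.p.\ every lineage completed by time $\sigma$, with duration $T$ and with $\ell$ lateral, $g$ leading and $m$ trailing steps, satisfies
\begin{equation}\label{chain}
\frac{\sqrt\e}{4\La^6}\,\ell+40\,m\log\La\le\lambda T+8g\log\La+4\La .
\end{equation}
\end{lemma}
\begin{proof}
Put $b=\La^5$. Fix a self-avoiding lattice path, and label each of its vertical steps as leading or trailing. Let $\mathcal E$ be the event that it becomes a lineage with these labels by time $\sigma$. Then
\begin{equation}\label{laplace}
\E\bigl(e^{-\lambda T}\mathbf 1_{\mathcal E}\bigr)\le\left(\frac b{b+\lambda}\right)^{\ell}\left(\frac{4\e}\lambda\right)^{g}\left(\frac{\e\delta}\lambda\right)^{m}.
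\end{equation}
{\bf Explanation:} Once a site of the path has arrived, the next step is made with the required label at rate at most $r$, where $r$ is $b$, $4\e$ or $\e\delta$ by Lemma \ref{l.rates}. Conditionally on the past, the waiting time $\tau\in(0,\infty]$ therefore dominates an exponential variable of rate $r$. Hence $\E e^{-\lambda\tau}\le r/(r+\lambda)$, and we multiply these bounds.

Let $\gamma=\lambda/(4b)=\sqrt\e/(4\La^6)$, and give a lineage the weight
\[
e^{-\lambda T+\gamma\ell}\La^{40m-8g}.
\]
Between two vertical steps, a self-avoiding path runs straight to the left or straight to the right. Since $e^\gamma b/(b+\lambda)\le b/(b+\lambda/2)$, the sum of the factors contributed by all choices of one such run is at most $1+4b/\lambda\le5b/\lambda$. A vertical step together with the run after it contributes at most
\[
2\cdot\frac{4\e\La^{-8}+\e\delta\La^{40}}{\lambda}\cdot\frac{5b}\lambda=10\La^7\bigl(4\La^{-8}+\delta\La^{40}\bigr)\le\frac12,
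\]
by \eqref{params}. So the expected total weight of the lineages from a given first site is at most $10b/\lambda\le10\La^6\sqrt n$. There are $O(n^2)$ possible first sites. By Markov's inequality, w.h.p.\ no lineage has weight more than $n^4$. Taking logarithms gives \eqref{chain}.
\end{proof}

\subsection{The cluster stays thin}
\begin{proof}[Proof of Theorem \ref{t.arm}]
Assume the conclusions of Lemmas \ref{l.wait} and \ref{l.chain}. The rest of the argument is deterministic. Fix a time $t\le\sigma$, and let $Y$ be the top row at that time. Let $w$ be a site of the cluster in row $Y$, and let $z$ be one in a row at least $Y-j$. Put
\[
N=2j+\lceil\La\rceil,\qquad y_0=\max(Y-N,0).
\]
Follow the line of descent from the seed to $z$, and let $P_z$ be the part of it that starts at its first site in row $y_0$. Define $P_w$ in the same way.

Let $P$ be either of these lineages, with parameters $T,\ell,g,m$. It starts no earlier than the time at which row $y_0$ is first reached. So $\lambda T\le N+1$ by Lemma \ref{l.wait}, and $P$ has at most $N$ upward leading steps. Suppose that it has $g^-$ downward leading steps. The last of them ends in a row at most $-g^-$, and $P$ must climb back from there through rows that are already occupied. Since $P$ ends in a row at least $-j$, we have $m\ge g^--j$, and so
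\begin{equation}\label{gbound}
g\le N+g^-\le m+2N.
\end{equation}
If $y_0>0$, then $P$ ends above row $0$, and it makes at least $g^-$ trailing steps into rows $y\le0$.

We claim that $P_z$ and $P_w$ start at the same site. If $y_0=0$, both start at the seed. Let $y_0>0$, and suppose that they start at different sites. Then they are disjoint, because each site has only one parent. Each of them enters each of the $N-j\ge N/2$ rows $y_0+1,\dots,Y-j$ by an upward step. In each of these rows, at most one of them contains the first particle to arrive there. So one of the two makes at least $N/4$ trailing steps into these rows. For that lineage $m\ge N/4+g^-$ and $g\le N+g^-$, and \eqref{chain} gives
\[
10N\log\La\le N+1+8N\log\La+4\La .
\]
This is false, since $N\ge\La$. The claim follows.

By \eqref{chain} and \eqref{gbound}, each of $P_z$ and $P_w$ satisfies
\[
\frac{\sqrt\e}{4\La^6}\,\ell\le N+1+16N\log\La+4\La\le17N\log\La .
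\]
The two lineages have a common start, and each lateral step has length $\e$. Using $N\le2\La(j+1)$, we obtain
\[
|z_1-w_1|\le272\sqrt\e\,\La^7(j+1)\log\La\le\theta(j+1).
\]
The same argument applies at the bottom. So the cluster is thin at every time $t\le\sigma$, including $\sigma$ itself. Hence $\sigma$ is the arrival time of the $n$th particle. The last display is now part (a) of the theorem, and the claim is part (b).
\end{proof}

\subsection{The speed of the tips}
For $\alpha,\beta\in[1,4]$, let $T(\alpha,\beta)$ be the first ring of a clock whose rate at time $t$ is $\e\alpha(1+\Pi_t)$, where $\Pi$ is a Poisson process of rate $2\beta$. As $\e\to0$,
\[
\Pr\bigl(\sqrt\e\,T(\alpha,\beta)>x\bigr)=\E\exp\left(-\e\alpha\int_0^{x/\sqrt\e}(1+\Pi_t)\,dt\right)\to e^{-\alpha\beta x^2}.
\]
The argument of Lemma \ref{l.wait} bounds this probability by $e^{-cx}+e^{-x^2/4}$. So $\sqrt\e\,T(\alpha,\beta)$ has bounded second moment, and its mean tends to $\frac12\sqrt{\pi/(\alpha\beta)}$. This limit is $\frac12$ when $\alpha=\beta=\sqrt\pi$.

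\begin{proof}[Proof of Theorem \ref{t.height}]
Fix a small $\eta>0$ and put $\alpha^\pm=\sqrt\pi\pm\eta$. Choose $i_0$ so that $\alpha_H,\beta_H<\sqrt\pi+\eta/2$ for $H>i_0$. Consider the period, before $\sigma$, during which row $i\ge i_0$ is the top row. The row starts with one site, and Lemma \ref{l.rates} tells us the following.
\begin{itemize}
\item Each of its sites makes a leading step at a rate between $\e\alpha^-$ and $\e\alpha^+$.
\item It gains sites at rate at least $2\alpha^-$.
\item Until a trailing step enters it, it is an interval and gains sites by lateral steps at rate at most $2\alpha^+$.
\item Trailing steps enter it at rate at most $\e\La^{22}=o(\sqrt\e)$.
\end{itemize}
By thinning Poisson processes we can therefore construct i.i.d.\ pairs $(T_i',T_i'')$, $i\ge i_0$, such that this period lasts at most $T_i''$, and at least $T_i'$ if row $i+1$ is reached by time $\sigma$. Here $T_i''$ has the law of $T(\alpha^-,\alpha^-)$. The variable $T_i'$ has the law of the minimum of $T(\alpha^+,\alpha^+)$ and an independent exponential variable of rate $\e\La^{22}$. Both $\sqrt\e\,T_i'$ and $\sqrt\e\,T_i''$ have mean $\frac12+O(\eta)+o(1)$ and bounded variance.

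By \eqref{range} we have $h_n\ge cn^{1/3}$. So Lemma \ref{l.wait} shows that the first $i_0$ rows take time $o(h_n/\sqrt\e)$. Apply Kolmogorov's inequality to the partial sums of $T_i'$ and of $T_i''$ for $i\le2h_n$, and then let $\eta\to0$. Write $t_n=h_n/(2\sqrt\e)$, and write $Y^\pm(t)$ for the heights at time $t$. We find that w.h.p.
\begin{equation}\label{speed}
Y^\pm(t)=2\sqrt\e\,t+o(h_n)\qquad\text{uniformly for }t\le\min(\sigma,\tfrac32t_n).
\end{equation}

Let $k(t)$ be the number of particles added by time $t$. The process $k(t)-\int_0^t2\pi\sqrt{H(s)}\,ds$, stopped at $\sigma$, is a martingale with variance at most $n$. So w.h.p.\ it is $o(n)$ throughout. As $H=Y^++Y^-+1$, \eqref{speed} gives
\begin{equation}\label{count}
k(t)=\frac{8\pi}3\e^{1/4}t^{3/2}+o(n)=n(t/t_n)^{3/2}+o(n)
\end{equation}
in the same range of $t$; the second equality is the definition of $h_n$. We have seen that $k(\sigma)=n$ w.h.p. It follows that $\sigma\approx t_n$, and eliminating $t$ between \eqref{speed} and \eqref{count} proves the theorem.
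\end{proof}

\subsection{The distribution of mass}
\begin{proof}[Proof of Theorem \ref{t.mass}]
Let $f$ and $\chi$ be smooth functions of compact support on $\R$, with $\chi=1$ on $[-1,1]$. Put $F(z)=\chi(z_1/h_n)f(z_2/h_n)$. Then $\Delta F=O_f(\e^2/h_n^2)$, and $\Delta F$ is supported on $O_f(h_n^2/\e)$ sites.

Suppose that $A=A_k$ is thin and $H\le3h_n$. By \eqref{glue}, the parent of the next particle has law $\nu=\Delta U_A/(2\pi\e)$. Let $I$ be the segment of Lemma \ref{l.compare}, and let $V$ and $v$ be as in Lemma \ref{l.slit}, translated to $I$. Then $\mu=\Delta V/(2\pi\e)$ is the discrete arcsine law on $I$. Summing by parts and using these two lemmas, we get
\[
\sum_zF(z)(\nu(z)-\mu(z))=\frac1{2\pi\e}\sum_z(U_A-V+v)(z)\,\Delta F(z)=O_f(\La^5\theta^{1/2}+\e^2)=o(1).
\]
On $A\cup I$ we have $F(z)=f(z_2/h_n)$, and the new particle is within one row of its parent. The discrete arcsine law, rescaled to $[-1,1]$, converges to the law of $\cos\pi\zeta$ as $H\to\infty$.

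Let $y_{k+1}$ be the row of particle $k+1$, and fix $\eta>0$. By Theorems \ref{t.height} and \ref{t.arm}, w.h.p.\ we have, uniformly for $\eta n\le k<n$,
\[
\E\bigl(f(y_{k+1}/h_n)\mid A_0,\dots,A_k\bigr)=\E f\bigl((k/n)^{2/3}\cos\pi\zeta\bigr)+o(1).
\]
The differences between the terms $f(y_{k+1}/h_n)$ and their conditional expectations are bounded martingale increments, so w.h.p.\ they sum to $o(n)$. Letting $\eta\to0$, we see that $\frac1n\sum_kf(y_k/h_n)$ converges in probability to $\E f(\xi^{2/3}\cos\pi\zeta)$. The limit law has no atoms, so the theorem follows.
\end{proof}

\section{Further Questions}
The main problem left open is to remove the upper limit on $n$.

\begin{conjecture}
For every sufficiently small fixed $\e$, the radius of $A_n$ is almost surely $n^{2/3+o(1)}$.
\end{conjecture}

For fixed $\e$ one expects rare events to split a tip eventually into two well separated arms. A proof would have to show that one of these arms wins, and Lemma \ref{l.rates}(c) no longer helps at that stage.

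Theorem \ref{t.mass} gives the exponent $1/3$ for the average number of particles in a row. Our bound on how far apart they can be is much weaker.

\begin{q}
For $\e=(\log n)^{-400}$, does $A_n$ occupy only $n^{1/3+o(1)}$ columns?
\end{q}

It would also be interesting to treat the rule of \cite{WS}, in which a walker stops as soon as it is adjacent to the cluster, and the anisotropic sticking rule of \cite{BRRT}.

\appendix
\section{Hitting estimates}\label{s.app}
Here we prove Lemma \ref{l.hit}. Beurling estimates for a fixed walk are known \cite{LL04}, but we need constants that do not depend on $\e$. We obtain them, at the price of logarithms, from two classical results.

The first is the Koml\'os--Major--Tusn\'ady coupling \cite{KMT}. For each fixed $p$, a rate-one simple random walk $Z$ on $\Z$ can be coupled with a Brownian motion so that, with probability at least $1-n^{-p}$, they differ by $O_p(\log n)$ up to time $n^p$. Our walk $X$ has independent coordinates $\e Z(t/\e^2)$ and $Z'(t)$, and $\e\ge1/n$. So $X$ can be coupled with a planar Brownian motion $W$ such that
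\begin{equation}\label{kmt}
\Pr\Bigl(\sup_{t\le n^{10}}|X_t-W_t|>L\Bigr)\le n^{-10},\qquad\text{where }1\le L=O(\La).
\end{equation}

The second is Beurling's estimate \cite[Section 3.8]{Lawler}. If $K\subset\R^2$ is compact and connected and $r\le\diam K$, then Brownian motion from $z$ moves distance $r$ before hitting $K$ with probability $O(\sqrt{\dist(z,K)/r})$.

\begin{proof}[Proof of Lemma \ref{l.hit}]
(a) Choose $w\in A\cap B(z,r)$. Suppose first that $r$ exceeds a large constant $r_1(\kappa)$. Then $A$ contains a path from $w$ to distance at least $r/(4\kappa)$. Donsker's theorem applies uniformly in $\e$, because both coordinates are rescaled copies of $Z$. So with probability bounded below, the walk closes a loop around $w$ inside $B(w,r/(5\kappa))$ before leaving $B(z,3r)$. This loop crosses the path, and lattice paths that cross share a site.

If $r\le r_1(\kappa)$, the walk can go directly to the row of $w$ and then run along that row to $w$ without leaving $B(z,3r)$. Vertical steps occur at rate $1$ and the horizontal coordinate has variance $t$, so this has probability bounded below in terms of $r_1(\kappa)$ alone.

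(b) Put $d=\dist(z,A)$. We may assume that $R\ge\La^6(1+d)$, since otherwise the bound exceeds $1$. Let $K$ be the union of the lattice edges joining sites of $A$. Define \emph{trials} of $X$ as follows. A trial starts whenever $X$ is within $2L$ of $A$ and no trial is in progress, and it ends when $X$ has moved more than $6L$. By (a), each trial hits $A$ with conditional probability at least $c$. So we can choose $M=O(\La)$ such that the first $M-1$ trials all miss $A$ with probability at most $n^{-10}$.

Let $\tau_0=0$, and let $\tau_{i+1}$ be the first time that $W$ hits $K$ after moving $20L$ from $W_{\tau_i}$. By Beurling's estimate, $W$ moves more than $R/(4M)$ during $[\tau_i,\tau_{i+1}]$ with probability $O(\sqrt{(d+L)M/R})$. Also, $W$ leaves $B(z,R)$ before time $n^{10}$ except with probability $O(n^{-8})$. Combining these facts with \eqref{kmt}, we see that, except with probability
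\[
O\bigl(M\sqrt{(d+L)M/R}+n^{-8}\bigr)=O\bigl(\La^2\sqrt{(1+d)/R}\bigr),
\]
we have $W_t\in B(z,R/4)$ and $|X_t-W_t|\le L$ for all $t\le\tau_M$.

In that case $X$ stays in $B(z,R)$ until time $\tau_M$. It is within $2L$ of $A$ at each of the times $\tau_1,\dots,\tau_M$, and it moves at least $18L$ in each interval between them. The range of one trial has diameter at most $14L$, so these times belong to different trials. Thus $X$ completes $M-1$ trials before leaving $B(z,R)$. Except with probability $n^{-10}$, one of them hits $A$.
\end{proof}

\end{document}
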